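\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newtheorem*{thma}{\textbf{Theorem A}}
\newtheorem*{thmb}{\textbf{Theorem B}}
\newtheorem*{thmc1}{\textbf{Theorem C1}}
\newtheorem*{thmc2}{\textbf{Theorem C2}}
\newtheorem*{thmd}{\textbf{Theorem D}}

\def\GK{{\operatorname{GKdim}}}
\def\Span{{\operatorname{Span}}}
\def\End{{\operatorname{End}}}

\begin{document}

\title{Simple nil algebras have exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every simple Jacobson radical algebra, over any field, has a finitely generated subalgebra of exponential growth. In particular, no simple nil algebra has finite Gel'fand-Kirillov dimension or intermediate growth, and every simple algebra of subexponential growth is primitive.

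We then use matrix wreath products to show that the underlying estimate is sharp up to a polynomial factor and a distortion, and prove that locally nilpotent chief factors of groups and Lie algebras of subexponential growth are abelian.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an associative algebra over a field $F$ and let $A'$ be its unital hull. With each finite-dimensional subspace $1\in V\subseteq A'$ one associates the function:
$$ g_V(n)=\dim_F V^n. $$
We say that $A$ has \textit{exponential growth} if $\lim_{n\rightarrow\infty}\sqrt[n]{g_V(n)}>1$ for some $V$, and \textit{subexponential growth} otherwise. The Gel'fand-Kirillov dimension of $A$ is:
$$ \GK(A)=\sup_V\ \limsup_{n\rightarrow\infty}\frac{\log g_V(n)}{\log n}. $$
These notions depend only on the finitely generated subalgebras of $A$, and we use them whether or not $A$ itself is finitely generated. See \cite{KrauseLenagan} for background.

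Two classical problems measure how far a nil algebra can be from a locally nilpotent one. The first asks whether a finitely generated nil algebra can be infinite-dimensional. Golod \cite{Golod} gave examples by a method which produces exponential growth. It later turned out that fast growth is unnecessary. Over countable fields, Lenagan and Smoktunowicz \cite{LS} found examples of finite GK-dimension, and with Young \cite{LSY} they reduced the bound to $3$. Over arbitrary fields, Bell and Young \cite{BellYoung} obtained examples below any given super-polynomial function. Greenfeld and Zelmanov \cite{GZ} showed that the growth of a nil algebra can follow any increasing submultiplicative function up to small errors, and that it can oscillate.

The second problem, which appears in Kaplansky's list \cite{Kaplansky}, asks whether a nil algebra can be simple. A theorem of Levitzki says that a locally nilpotent algebra cannot. S\k{a}siada constructed a simple Jacobson radical ring (see \cite{SasiadaCohn}), and Smoktunowicz \cite{Smoktunowicz} constructed a simple nil algebra over every countable field. A shorter construction was recently given by Gubarev \cite{Gubarev}.

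Can these two phenomena be combined? That is, can a simple nil algebra, or at least a simple radical algebra, have finite GK-dimension or intermediate growth? As far as we know this has remained open. The results above might suggest a positive answer, all the more so since radical algebras of quadratic growth exist \cite{SmoktunowiczYoung}. We prove that the answer is negative over every field.

\begin{thma}[{Simple radical algebras}]
Let $A$ be a simple Jacobson radical algebra over an arbitrary field. Then there is a finite-dimensional subspace $1\in V\subseteq A'$ such that:
$$ g_V(3m)\geq 2^m\ \ \text{for all}\ m\geq 1. $$
In particular, $A$ has exponential growth.
\end{thma}

\begin{cor} \label{primitive}
There is no simple nil algebra of subexponential growth, and in particular none of finite GK-dimension. Every simple algebra of subexponential growth is both left and right primitive.
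\end{cor}

Thus Levitzki's theorem extends from locally nilpotent algebras to all radical algebras of subexponential growth. Simplicity enters only through the existence of an idempotent ideal which is finitely generated \textit{as a two-sided ideal}. Nakayama's lemma requires generators on one side, and S\k{a}siada's ring shows that in general this makes a difference. Under a growth assumption it does not.

\begin{thmb}[{Idempotent ideals}]
Let $A$ be an algebra of subexponential growth and let $I=I^2$ be an ideal of $A$ which is finitely generated as a two-sided ideal. Then $I$ is generated by a finitely generated right ideal $K$ with $K^2=K$. The same holds with left ideals. If $I$ is contained in the Jacobson radical of $A$ then $I=0$.
\end{thmb}

Finitely generated idempotent one-sided ideals also occur in Whitehead's construction of projective modules with a given trace ideal \cite{Whitehead}.

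Our approach resembles a construction in \cite{GZ}. There the growth of a nil algebra is governed by a locally nilpotent algebra which is built by repeated doubling, following \cite{SmoktunowiczBartholdi}, and whose letters carry levels. A matrix wreath product \cite{AAJZ} then determines the length of the letters of each level as words in finitely many generators. Our lower bound also relates levels, lengths and growth, but in the opposite direction. A simple algebra contains a doubling scheme in which all levels have the same length, and we show that in a radical algebra $m$ levels of any such scheme produce $2^m$ linearly independent elements.

To make this precise, let $R$ be a finitely generated algebra and let $1\in V\subseteq R'$ be a finite-dimensional generating subspace. A \textit{tower} is a sequence $x_0,x_1,x_2,\dots$ in $R$ such that:
$$ x_0\neq 0,\ \ \ x_{j-1}\in Vx_jVx_jV\ \ \text{for all}\ j\geq 1. $$
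The elements of a tower generate a non-zero idempotent ideal.

\begin{thmc1}[{Towers: Lower bound}]
Suppose that $R$ is Jacobson radical and has a tower with $x_j\in V^{\ell_j}$ for all $j\geq 1$. Then for every $m\geq 1$:
$$ g_V(\ell_1+\cdots+\ell_m+2m)\geq 2^m. $$
\end{thmc1}

The wreath product construction of \cite{AAJZ,GZ} shows that the number $2^m$ is correct, up to a factor coming from the base algebra.

\begin{thmc2}[{Towers: Upper bound}]
Let $B$ be a finitely generated, infinite-dimensional nil algebra with growth function $g_B$. Let $4\leq \ell_1<\ell_2<\cdots$ be integers and put $m(n)=\#\{j\geq 1\ |\ \ell_j\leq n+2\}$. Then there is a finitely generated nil algebra $R$, with a generating subspace $V$ and a tower, such that $x_j\in V^{\ell_j}$ for all $j\geq 1$ and:
$$ g_V(n)\leq 7\cdot 2^{m(n)}g_B(n)^2\ \ \text{for all}\ n\geq 1. $$
\end{thmc2}

In particular, the finite generation of $I$ cannot be omitted from Theorem B.

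\begin{cor} \label{sharp}
Over every countable field there is a finitely generated nil algebra of GK-dimension at most $6$ which contains a non-zero idempotent ideal.
\end{cor}

Our last result concerns groups and Lie algebras. Here too, subexponential growth means that all finitely generated subgroups, or subalgebras, grow subexponentially. A locally nilpotent chief factor of a group need not be abelian: McLain's characteristically simple $p$-group \cite{McLain} is a minimal normal subgroup of its holomorph. We show that this requires exponential growth.

\begin{thmd}[{Chief factors}]
In a group or a Lie algebra of subexponential growth, every locally nilpotent chief factor is abelian.
\end{thmd}

\textit{Conventions}. Algebras need not be unital. We let $A'=A$ if $A$ is unital and $A'=F+A$ otherwise. A product of subspaces is the span of the products of their elements. An algebra $A$ is simple if $A^2\neq 0$ and its only ideals are $0$ and $A$.

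\section{Dyadic products}

Fix an algebra $A$, an ideal $I\triangleleft A$ and an integer $m\geq 1$. Suppose that we are given finite-dimensional subspaces $X_0,\dots,X_m\subseteq I$ and $U_1,\dots,U_m\subseteq A'$ such that:
$$ (*)\ \ \ \ \ X_{j-1}\subseteq U_jX_jU_jX_jU_j\ \ \text{for}\ 1\leq j\leq m. $$
Applying $(*)$ repeatedly, one can write each element of $X_0$ as a sum of products having $2^m$ factors from $X_m$. These products are long. However, an initial segment of such an expansion consists of at most $m$ complete dyadic blocks, and each complete block is an element of one of the spaces $X_j$. This suggests the following definition. Let:
$$ Y_j(0)=U_j,\ \ \ Y_j(1)=U_jX_jU_j. $$
For an integer $0\leq s<2^m$ with binary expansion $s=\sum_{j=1}^m e_j2^{m-j}$, let:
$$ P_s=Y_1(e_1)Y_2(e_2)\cdots Y_m(e_m). $$
We call $P_0,\dots,P_{2^m-1}$ the \textit{dyadic products}. The next lemma is the rule for carrying in binary addition.

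\begin{lem} \label{carry}
We have $P_{s+1}\subseteq P_sI$ for all $0\leq s<2^m-1$, and $X_0\subseteq P_{2^m-1}I$.
\end{lem}
\begin{proof}
We claim that for $0\leq j\leq m$:
$$ (**)\ \ \ \ \ X_j\subseteq Y_{j+1}(1)\cdots Y_m(1)\cdot I. $$
For $j=m$ this says that $X_m\subseteq I$. If $(**)$ holds for some $j\geq 1$, then by $(*)$:
$$ X_{j-1}\subseteq Y_j(1)X_jU_j\subseteq Y_j(1)Y_{j+1}(1)\cdots Y_m(1)\cdot IU_j, $$
and $IU_j\subseteq I$. The claim follows by downward induction. Its case $j=0$ is the second assertion of the lemma.

Now let $s<2^m-1$ and let $j$ be the position of the last zero among the digits of $s$. The digits of $s$ and of $s+1$ are, respectively:
$$ (e_1,\dots,e_{j-1},0,1,\dots,1)\ \ \ \text{and}\ \ \ (e_1,\dots,e_{j-1},1,0,\dots,0). $$
Put $C=Y_1(e_1)\cdots Y_{j-1}(e_{j-1})$, with $C=F$ if $j=1$. Using $(**)$ we get:
\begin{eqnarray*}
P_{s+1} & = & C\cdot U_jX_jU_j\cdot U_{j+1}\cdots U_m \\
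& \subseteq & C\cdot U_j\cdot Y_{j+1}(1)\cdots Y_m(1)\cdot I\cdot U_jU_{j+1}\cdots U_m \\
& \subseteq & P_sI,
\end{eqnarray*}
as claimed.
\end{proof}

We now apply the pigeonhole principle to $2^m$ short products, in the manner of Milnor's lemma on groups of subexponential growth \cite{Milnor}.

\begin{prop} \label{stable}
Suppose that $\dim_F\left(P_0+\cdots+P_{2^m-1}\right)<2^m$. Then there is a finite-dimensional subspace $Q$, which is a sum of dyadic products, such that:
$$ Q\subseteq QI\ \ \ \text{and}\ \ \ X_0\subseteq QI. $$
\end{prop}
\begin{proof}
For $0\leq s<2^m$ let $Q_s=P_s+P_{s+1}+\cdots+P_{2^m-1}$, and let $Q_{2^m}=0$. By Lemma \ref{carry}, for every $0\leq s<2^m$ we have:
$$ Q_{s+1}\subseteq Q_sI\ \ \ \text{and}\ \ \ X_0\subseteq Q_sI. $$
The chain $Q_0\supseteq Q_1\supseteq\cdots\supseteq Q_{2^m}=0$ has $2^m$ inclusions, whereas $\dim_F Q_0<2^m$. Hence $Q_s=Q_{s+1}$ for some $s<2^m$, and we take $Q=Q_s$.
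\end{proof}

Let us say that an ideal $I\triangleleft A$ has the \textit{Nakayama property} if the only finite-dimensional subspace $Q\subseteq A'$ satisfying $Q\subseteq QI$ is $Q=0$.

\begin{lem} \label{nakayama}
Every ideal contained in the Jacobson radical of $A$ has the Nakayama property.
\end{lem}
\begin{proof}
Such an ideal $I$ lies in the Jacobson radical of $A'$. If $Q\subseteq QI$ then the finitely generated right $A'$-module $M=QA'$ satisfies $M=MI$. So $M=0$ by Nakayama's lemma.
\end{proof}

\section{Growth of radical algebras}

\subsection{Towers}

\begin{proof}[{Proof of Theorem C1}]
Take $I=R$, $X_j=Fx_j$ and $U_j=V$. Then $(*)$ holds. Both $Y_j(0)$ and $Y_j(1)$ are contained in $V^{\ell_j+2}$, so all dyadic products lie in $V^{\ell_1+\cdots+\ell_m+2m}$.

If this space had dimension less than $2^m$, Proposition \ref{stable} would give a finite-dimensional subspace $Q\subseteq QR$ with $x_0\in QR$. By Lemma \ref{nakayama} we would have $Q=0$, and hence $x_0=0$, a contradiction.
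\end{proof}

\subsection{Idempotent ideals and simple algebras}

\begin{prop} \label{idempotent}
Let $I=I^2$ be an ideal of an algebra $A$, generated as a two-sided ideal by a finite-dimensional subspace $X$. Then there is a finite-dimensional subspace $1\in V\subseteq A'$ with the following property. If $g_V(3m)<2^m$ for some $m\geq 1$, then there is a finite-dimensional subspace $Q$ such that $Q\subseteq QI$ and $X\subseteq QI$.
\end{prop}
\begin{proof}
We have $X\subseteq I^2=A'XA'XA'$. Since $X$ is finite-dimensional, there is a finite-dimensional subspace $1\in U\subseteq A'$ with $X\subseteq UXUXU$. Let $V=U+X$.

Given $m$, condition $(*)$ holds with $X_j=X$ and $U_j=U$ for all $j$. All dyadic products lie in $V^{3m}$, so the assertion follows from Proposition \ref{stable}.
\end{proof}

\begin{proof}[{Proof of Theorem A}]
Pick $0\neq x\in A$. By simplicity, $x$ generates $A$ as an ideal and $A^2=A$. Let $V$ be given by Proposition \ref{idempotent} for $I=A$ and $X=Fx$.

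Suppose that $g_V(3m)<2^m$ for some $m$. We obtain a finite-dimensional subspace $Q\subseteq QA$ with $x\in QA$. By Lemma \ref{nakayama} we have $Q=0$, contradicting $x\neq 0$.
\end{proof}

\begin{proof}[{Proof of Corollary \ref{primitive}}]
Nil algebras are Jacobson radical, so the first assertion is a special case of Theorem A. If $A$ is simple of subexponential growth then, by Theorem A, it is not radical. It therefore has a proper left primitive ideal and a proper right primitive ideal. Both are zero by simplicity.
\end{proof}

\begin{proof}[{Proof of Theorem B}]
Let $X$ be a finite-dimensional subspace generating $I$, and let $V$ be given by Proposition \ref{idempotent}. Since $A$ has subexponential growth, $g_V(3m)<2^m$ for $m\gg 1$. So there is a finite-dimensional subspace $Q$ with $Q\subseteq QI$ and $X\subseteq QI$.

Consider the finitely generated right ideal $K=QA'$. From $Q\subseteq QI$ we get $K=QI\subseteq I$. Since $X\subseteq K$, it follows that $A'K=I$. Therefore:
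$$ K^2=QA'K=QI=K. $$
For left ideals, apply the same argument to the opposite algebra. Finally, if $I$ lies in the Jacobson radical then $Q=0$ by Lemma \ref{nakayama}, and so $I=0$.
\end{proof}

The last step uses only the Nakayama property. We record this for use in Section 5.

\begin{cor} \label{general}
Let $A$ be an algebra of subexponential growth. If an idempotent ideal of $A$ is finitely generated as a two-sided ideal and has the Nakayama property, then it is zero.
\end{cor}

\subsection{Graded algebras}

Theorem A also has a graded form. A graded algebra $A$ is graded-simple if $A^2\neq 0$ and its only graded ideals are $0$ and $A$.

\begin{cor}
Let $A$ be a graded-simple algebra, graded by an arbitrary group, whose identity component $A_e$ is Jacobson radical. Then $A$ has exponential growth. This applies in particular if all homogeneous elements of $A$ are nilpotent.
\end{cor}
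\begin{proof}
Pick a homogeneous element $x\neq 0$. It generates the ideal $A=A^2$. In the proof of Proposition \ref{idempotent} take $X=Fx$ and enlarge $U$ to a finite-dimensional graded subspace. Then all dyadic products are graded. If the growth is subexponential, we obtain a finite-dimensional graded subspace $Q\subseteq QA$ with $x\in QA$. In particular, $Q\neq 0$.

Let $q_1,\dots,q_k$ be a minimal set of homogeneous generators of the right ideal $QA'$. Then $q_1=\sum_{i} q_ic_i$ with $c_i\in A$. Taking homogeneous components, we may assume that $c_1\in A_e$. Now $1-c_1$ is invertible in $A'$, so the generator $q_1$ is redundant, a contradiction.
\end{proof}

\section{Matrix wreath products with prescribed towers}

In this section we make the levels of a tower long, using the matrix wreath product of Alahmadi, Alsulami, Jain and Zelmanov \cite{AAJZ} as in \cite{GZ}. We include the few computations that are needed.

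Let $A$ and $B$ be algebras and let $\gamma\colon B'\rightarrow A$ be a linear map. The algebra $B'$ acts faithfully on $B'\otimes_F A'$ by left multiplication on the first factor. For $a\in A'$ define an operator $c_a$ on this space by:
$$ c_a(\beta\otimes\alpha)=1\otimes a\gamma(\beta)\alpha. $$
Put $c=c_1$, and let $R\subseteq \End_F(B'\otimes_F A')$ be the subalgebra generated by $B$ and $c$. The map $a\mapsto c_a$ is linear, and for $a,a'\in A'$ and $b\in B'$ we have:
$$ (\dagger)\ \ \ \ \ c_a\,b\,c_{a'}=c_{a\gamma(b)a'}. $$
Indeed, both sides send $\beta\otimes\alpha$ to $1\otimes a\gamma(b)a'\gamma(\beta)\alpha$.

Suppose that $B$ is finitely generated. Fix a finite-dimensional generating subspace $1\in W\subseteq B'$ and write $g_B(n)=\dim_F W^n$. Let $V=W+Fc$.

\begin{lem}[{cf.~\cite[Sections 3, 4]{AAJZ} and \cite[Section 2]{GZ}}] \label{wreath}
Let $A(n)$ be the subalgebra of $A$ generated by $\gamma(W^n)$. Then:
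$$ g_V(n)\leq g_B(n)+g_B(n)^2\left(1+\dim_F A(n)\right). $$
If $B$ is nil and $A$ is locally nilpotent then $R$ is nil.
\end{lem}
\begin{proof}
Consider a product of at most $n$ factors, each of which is $c$ or belongs to $W$. If $c$ does not occur, the product lies in $W^n$. Otherwise, by $(\dagger)$, it has the form $bc_ab'$ with $b,b'\in W^n$ and $a\in F+A(n)$. This proves the inequality.

Let $K$ be the ideal of $R$ generated by $c$. Any $y\in K$ is a sum of elements $bc_ab'$ with $b,b'\in W^n$ and $a\in F+A(n)$, for some $n$. By $(\dagger)$, the power $y^{N+1}$ is a sum of elements $bc_ab'$ with $a\in A(2n)^N$. If $A$ is locally nilpotent then $A(2n)$ is nilpotent, and hence so is $y$. Thus $K$ is nil. Since $R/K$ is a homomorphic image of $B$, the second assertion follows.
\end{proof}

\begin{proof}[{Proof of Theorem C2}]
Let $T$ be the commutative algebra with basis $t^r$, where $r$ ranges over the dyadic rationals in $[0,1]$. Multiplication is given by $t^rt^{r'}=t^{r+r'}$ if $r+r'\leq 1$, and $t^rt^{r'}=0$ otherwise. For $m\geq 0$ let:
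$$ T_m=\Span_F\{t^{k/2^m}\ |\ 1\leq k\leq 2^m\},\ \ \ A_m=Fe_{21}+M_2(T_m)\subseteq M_2(T). $$
Each $A_m$ is a nilpotent algebra, since $M_2(T_m)$ is a nilpotent ideal of it and $e_{21}^2=0$. Its dimension is $4\cdot 2^m+1$. The union $A=\bigcup_m A_m$ is locally nilpotent. The elements $a_j=t^{1/2^j}e_{12}\in A_j$ satisfy:
$$ a_j\,e_{21}\,a_j=a_{j-1}\ \ \text{for}\ j\geq 1. $$

Since $B$ is infinite-dimensional, the chain $F\subset W\subset W^2\subset\cdots$ is strictly increasing. Choose a basis of $B'$ containing $1$ such that each $W^n$ is spanned by basis elements. Pick basis elements $b_0\in W\setminus F$ and $b_j\in W^{\ell_j-2}\setminus W^{\ell_j-3}$ for $j\geq 1$. They are distinct because $4\leq\ell_1<\ell_2<\cdots$. Define:
$$ \gamma(b_0)=e_{21},\ \ \ \gamma(b_j)=a_j\ \ \text{for}\ j\geq 1, $$
and let $\gamma$ vanish on the remaining basis elements.

We have $\gamma(W^n)\subseteq A_{m(n)}$. By Lemma \ref{wreath}, the algebra $R$ is nil and:
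$$ g_V(n)\leq g_B(n)+g_B(n)^2\left(4\cdot 2^{m(n)}+2\right)\leq 7\cdot 2^{m(n)}g_B(n)^2. $$

It remains to find the tower. Let $x_j=c_{a_j}$ for $j\geq 0$. By $(\dagger)$, for every $j\geq 1$:
$$ x_j=cb_jc\in V^{\ell_j}\ \ \ \text{and}\ \ \ x_{j-1}=x_jb_0x_j. $$
Finally, $x_0(b_0\otimes 1)=1\otimes te_{11}\neq 0$, so $x_0\neq 0$.
\end{proof}

\begin{proof}[{Proof of Corollary \ref{sharp}}]
By \cite{LSY}, over a countable field there is a finitely generated, infinite-dimensional nil algebra $B$ with $\GK(B)\leq 3$. Apply Theorem C2 with $\ell_j=2^{2^j}$. Then $2^{m(n)}\leq \log_2(n+2)$, so $\GK(R)\leq 6$. The tower generates a non-zero idempotent ideal.
\end{proof}

\begin{rem}
Take the same $B$ and $\ell_j=\lceil 2^{j/\alpha}\rceil+j+2$, where $\alpha>0$. By Theorem C1, every finitely generated radical algebra with a tower of these lengths has GK-dimension at least $\alpha$. By Theorem C2, there is a nil one of GK-dimension at most $\alpha+6$. So the least possible growth increases as the levels become shorter. Theorem A corresponds to the extreme case of bounded lengths.
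\end{rem}

\section{Applications to groups and Lie algebras}

The ideals which arise from normal subgroups and Lie ideals are usually far from being radical. They may nevertheless have the Nakayama property, because it passes to free extensions.

\begin{lem} \label{induction}
Let $S\subseteq R$ be unital algebras such that $R$ is a free left $S$-module. Let $\mathfrak{a}\triangleleft S$ be an ideal such that $I=\mathfrak{a}R$ is a two-sided ideal of $R$. If $\mathfrak{a}$ has the Nakayama property in $S$, then $I$ has the Nakayama property in $R$.
\end{lem}
\begin{proof}
Write $R=\bigoplus_\lambda Se_\lambda$, so that $I=\bigoplus_\lambda\mathfrak{a}e_\lambda$. Let $Q\subseteq QI$ be finite-dimensional, and let $Q_0\subseteq S$ be the finite-dimensional space spanned by the coordinates of the elements of $Q$. Since $e_\lambda I\subseteq I$, we have:
$$ Q\subseteq QI\subseteq\sum_\lambda Q_0e_\lambda I\subseteq Q_0I=\bigoplus_\lambda Q_0\mathfrak{a}e_\lambda. $$
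Comparing coordinates gives $Q_0\subseteq Q_0\mathfrak{a}$. Hence $Q_0=0$, and so $Q=0$.
\end{proof}

We write $\omega(H)$ for the augmentation ideal of the group algebra, or of the universal enveloping algebra, of $H$.

\subsection{Groups}

\begin{prop} \label{groups}
Let $G$ be a group of subexponential growth and let $N$ be a perfect normal subgroup which is the normal closure of a finite set. Suppose that, for some prime $p$, every finitely generated subgroup of $N$ is residually a finite $p$-group. Then $N=1$.
\end{prop}
\begin{proof}
Let $S=\mathbb{F}_p[N]$ and $R=\mathbb{F}_p[G]$. Then $R$ has subexponential growth and is a free left $S$-module. The ideal $I=\omega(N)R=R\omega(N)$ is generated by the elements $g-1$, where $g$ ranges over a finite set of normal generators of $N$. Since $N$ is perfect, $\omega(N)^2=\omega(N)$, and therefore $I^2=I$.

We claim that $\omega(N)$ has the Nakayama property in $S$. Let $Q\subseteq Q\omega(N)$ be finite-dimensional. This inclusion involves only finitely many group elements, so there is a finitely generated subgroup $H\leq N$ with $Q\subseteq\mathbb{F}_p[H]$ and $Q\subseteq Q\omega(H)$. Thus $Q\subseteq\bigcap_n\omega(H)^n$. This intersection is zero. Indeed, a non-zero element of $\mathbb{F}_p[H]$ has a non-zero image in the group algebra of some finite $p$-quotient of $H$, where the augmentation ideal is nilpotent.

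By Lemma \ref{induction}, $I$ has the Nakayama property. By Corollary \ref{general}, $I=0$, and so $N=1$.
\end{proof}

\subsection{Lie algebras}

We use the following theorem of Smith \cite{Smith}: if a finitely generated Lie algebra has subexponential growth, then so does its universal enveloping algebra.

\begin{prop} \label{Lie}
Let $L$ be a Lie algebra of subexponential growth over an arbitrary field. Let $N=[N,N]$ be a locally nilpotent ideal of $L$ which is finitely generated as an ideal. Then $N=0$.
\end{prop}
\begin{proof}
Let $S=U(N)$ and $R=U(L)$. Every finite subset of $R$ lies in the enveloping algebra of a finitely generated subalgebra of $L$, so $R$ has subexponential growth by Smith's theorem. By the Poincar\'e-Birkhoff-Witt Theorem, $R$ is a free left $S$-module. The ideal $I=\omega(N)R=R\omega(N)$ is generated by any set which generates $N$ as an ideal of $L$. It is idempotent, because $N=[N,N]\subseteq\omega(N)^2$.

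Let $Q\subseteq S$ be finite-dimensional with $Q\subseteq Q\omega(N)$. As before, $Q\subseteq\bigcap_n\omega(H)^n$ for some finitely generated subalgebra $H\leq N$. Here $H$ is nilpotent and finite-dimensional. Choose a basis of $H$ adapted to its lower central series, and give each basis element the index of the last term containing it as its weight. Then $\omega(H)^n$ lies in the span of the ordered monomials of weight at least $n$. Hence the intersection is zero, and $\omega(N)$ has the Nakayama property.

By Lemma \ref{induction} and Corollary \ref{general} we get $I=0$, and so $N=0$.
\end{proof}

\begin{proof}[{Proof of Theorem D}]
Subexponential growth is inherited by quotients. We may therefore assume that the chief factor is a minimal normal subgroup, or a minimal ideal, $N$. Suppose that $N$ is not abelian. By minimality it is perfect, and it is generated, as a normal subgroup or as an ideal, by one element. For Lie algebras this contradicts Proposition \ref{Lie}.

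In a locally nilpotent group, the elements of $p$-power order form a characteristic subgroup for each prime $p$. By minimality, $N$ is therefore either a $p$-group or torsion-free. In the first case its finitely generated subgroups are finite $p$-groups. In the second case they are finitely generated torsion-free nilpotent groups, and by Gruenberg's theorem \cite{Gruenberg} such groups are residually finite $p$-groups for every $p$. Both cases contradict Proposition \ref{groups}.
\end{proof}

\end{document}
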